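\documentclass{amsart}
\usepackage{amsfonts,amssymb,amsthm,amsmath}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\Ext}{\operatorname{Ext}}
\newcommand{\F}{\mathbb F}

\begin{document}
\title{Nontriviality of unstable homotopy groups of spheres in long ranges of stems}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
It is proved that $\pi_{n+k}(S^n)\ne 0$ for all $n$ and $k$ with $Cn^{4/3}\le k\le n^4/C$, where $C$ is an absolute constant. Moreover, the order of such a group has at least $k^{1/4}/(C\log k)$ distinct prime divisors. The elements are unstable compositions built from the $\beta$-family, at primes which depend on $n$ and $k$.
\end{abstract}

\maketitle

\section{Introduction}

Composition is one of the few tools that produce elements of homotopy groups of spheres far beyond the range of the tables. This is a reason to study it in unstable spectral sequences, as Ivanov, Mikhailov and Wu do in \cite{Leibniz}. A basic test for any such tool is to decide which groups $\pi_{n+k}(S^n)$ are non-zero.

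Serre \cite{Serre} proved that for each $n\geq 2$ infinitely many of them are. For $2\le n\le 5$ all of them are non-zero, by results of Curtis \cite{Curtis}, Mahowald \cite{Mahowald}, Mori \cite{Mori}, Gray \cite{Gray}, and Ivanov, Mikhailov and Wu \cite{IMW}. These results rest on elements related to the image of $J$. For higher spheres such elements leave permanent gaps: if $n\equiv\pm1 \pmod 8$ and $k\equiv 4,5\pmod 8$, then the $v_1$-periodic homotopy of $S^n$ in the stem $k$ vanishes at every prime (see \cite{Davis}, \cite{Thompson}). Explicit computations, such as \cite{Toda} and \cite{Baer}, treat a bounded range at each prime. Periodic families of greater height, such as those of \cite{BHHM} in the stable case, fill particular residue classes. We do not know of an earlier result which, for all large $n$, excludes zero groups from long intervals of unstable stems.

The main result of this paper is of this kind. We show (Theorem \ref{main}) that there is a constant $C$ such that
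$$\pi_{n+k}(S^n)\neq 0\qquad\text{whenever}\qquad Cn^{4/3}\le k\le n^4/C,$$
with no congruence conditions on $n$ or $k$. Moreover, these groups are large: each of them has an element whose order is a product of at least $k^{1/4}/(C\log k)$ distinct primes.

This follows from a statement about a single prime, Theorem \ref{fixedprime}. At a large prime $p$ it gives non-zero elements in a positive proportion of the stems of size about $p^4$. Products of $\beta$-elements alone occupy a proportion $O(1/p)$ of these stems. The missing parameter comes from the EHP sequence. The relation $\alpha_1\beta_1^2\beta_{p+1}=0$ allows us to lift a product of $\beta$-elements along a chain of $\ell$ cells attached by $\alpha_1$, and $\ell$ can be as large as a fixed fraction of $p$. Given $n$ and $k$, we then find suitable primes by an exponential sum estimate of Matom\"aki and Shao \cite{MS}.

Unstable elements coming from chains of $\alpha_1$-attachments go back to Toda \cite{Toda}, who worked in stems up to about $2p^3$. The reduction of $\beta_s$ that we use is due to Oka and Shimomura \cite{OS}. Equidistribution of fractions such as $k/p$ over the primes is a classical subject; see \cite{MRSTT} for a recent use of it.

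The natural final question is whether every sphere $S^n$, $n\geq2$, has only finitely many zero homotopy groups. We do not settle it, and we say nothing about the stems $k<Cn^{4/3}$. The conjecture of \cite{IMW} on the $2$-components of $\pi_*(S^3)$ is also out of reach of our method.

\section{Products of $\beta$-elements and stunted classifying spaces}

In this section and in \ref{sub_desusp}--\ref{sub_fixed}, $p$ is a sufficiently large prime, $q=2p-2$, and all spaces and spectra are localized at $p$. We write $x\doteq y$ if $x$ and $y$ differ by a unit. For a $BP_*BP$-comodule $M$ we put $\Ext(M)=\Ext_{BP_*BP}(BP_*,M)$. Our reference for the Adams--Novikov spectral sequence is \cite{Ravenel}.

\subsection{Leading terms}

Call a finite spectrum $T$ {\bf sparse} if $BP_*T$ is concentrated in one residue class $c$ modulo $q$. Let $\xi\in\pi_tT$, and define $s$ by $0\le s<q$ and $s\equiv c-t \pmod q$. Only the filtrations $s,s+q,s+2q,\dots$ of the Adams--Novikov spectral sequence contribute to $\pi_tT$, and $d_r=0$ for $2\le r\le q$. Hence $\xi$ has a well-defined {\bf leading term}
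$$[\xi]\in\Ext^{s,t+s}(BP_*T),$$
which may be zero. If $[\xi]\ne0$, then $\xi\neq0$.

Leading terms are natural for maps of sparse spectra with the same $c$. They are multiplicative as long as the sum of the filtrations is less than $q$. Suppose that a cofibre sequence $T'\to T\to T''$ of sparse spectra induces a short exact sequence in $BP$-homology, with connecting homomorphism $\delta$ on $\Ext$. Then the geometric boundary theorem \cite[2.3.4]{Ravenel} gives
\begin{equation}\label{eq_boundary}
[\partial\xi]=\pm\delta[\xi]\qquad\text{for }\xi\in\pi_*T'',\ \ s+1<q.
\end{equation}

Recall that the Smith--Toda complex $V(1)$ has $BP_*V(1)=BP_*/(p,v_1)$, and that it has a self-map $v$ inducing multiplication by $v_2$ \cite{Smith}. The element $\beta_s$ is the composite of the inclusion of the bottom cell, the map $v^s$ and the projection to the top cell. Its stem is
$$|\beta_s|=2s(p^2-1)-2p,$$
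and its leading term has filtration $2$.

\subsection{A quotient of $BP_*BP$}

Put
$$A=BP_*/(p,v_1)=\F_p[v_2,v_3,\dots],\qquad \Gamma=BP_*BP/(p,v_1,t_1^p,t_2,t_3,\dots)=A[t_1]/(t_1^p).$$
Modulo $(p,v_1)$ the formal group law $F$ agrees with $x+y$ in degrees less than $p^2$. So in $\Gamma\otimes_A\Gamma$ the identity $\sum^F\Delta t_i=\sum^F t_i\otimes t_j^{p^i}$ gives $\Delta t_1=t_1\otimes1+1\otimes t_1$ and $\Delta t_i=0$ for $i\ge2$. Thus $(A,\Gamma)$ is a quotient Hopf algebroid, and it is split over the Hopf algebra $\F_p[t_1]/(t_1^p)$.

A $\Gamma$-comodule $N$ has an operator $D$ of degree $-q$, dual to $t_1$, with $D^p=0$. Its cohomology $H^*(N)=\Ext_\Gamma^*(A,N)$ is the cohomology of the algebra $\F_p[D]/(D^p)$ with coefficients in $N$. In particular,
\begin{equation}\label{eq_even}
H^{2r}(N)=b_0^r\cdot(\ker D/\operatorname{im}D^{p-1}),\qquad r\ge1,
\end{equation}
where $b_0\in H^{2,pq}$ is the periodicity class. If $N$ is free over $\F_p[D]/(D^p)$, then $H^s(N)=0$ for $s>0$. On $A$ the operator $D$ is a derivation. The formulas
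\begin{equation}\label{eq_etaR}
\eta_Rv_2\equiv v_2,\qquad \eta_Rv_3\equiv v_3+v_2t_1^{p^2}-v_2^pt_1\pmod{p,v_1}
\end{equation}
show that $Dv_2=0$ and $Dv_3=\pm v_2^p$. For a $BP_*BP$-comodule $M$ we denote the reduction map by
$$\rho:\Ext^s(M)\longrightarrow H^s(A\otimes_{BP_*}M).$$

\begin{lemma}\label{lem_nonorm}
Let $J$ be a non-negatively graded $\F_p[D]$-module with $D^a=0$ for some $a\le 3p/4$, and let $r\ge1$. In internal degrees at most $p^4/5$,
$$H^{2r}(A\otimes J)=b_0^r\cdot\ker D.$$
In particular, in these degrees the inclusion of a submodule of $J$ induces an injection on $H^{2r}(A\otimes -)$.
\end{lemma}
\begin{proof}
An element of $A$ of degree at most $p^4/5$ is a polynomial in $v_2$ and $v_3$, of degree less than $p/9$ in $v_3$. The operator $D$ lowers the degree in $v_3$. Since $p/9+3p/4<p-1$, the operator $D^{p-1}$ vanishes on $A\otimes J$ in degrees at most $p^4/5$. Now apply \eqref{eq_even}.
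\end{proof}

By \cite{OS}, modulo $(p,v_1)$ the class $[\beta_s]$ is the sum of a unit multiple of $sv_2^{s-1}b_0$ and a multiple of the cocycle $2t_2\otimes t_1^p+t_1\otimes t_1^{2p}$. This cocycle vanishes in $\Gamma\otimes_A\Gamma$. Hence for $r\le p-2$
\begin{equation}\label{eq_beta}
\rho[\beta_{s_1}\cdots\beta_{s_r}]\doteq s_1\cdots s_r\,v_2^{s_1+\dots+s_r-r}\,b_0^r .
\end{equation}
By Lemma \ref{lem_nonorm}, this class is non-zero if no $s_i$ is divisible by $p$ and the internal degree is at most $p^4/5$.

\subsection{A relation in the stable stems}

\begin{lemma}\label{lem_relation}
$\alpha_1\beta_1^2\beta_{p+1}=0$.
\end{lemma}
\begin{proof}
Let $\theta\in\pi_*V(1)$ be obtained by applying $v^p$ to $\alpha_1\beta_1^2$ on the bottom cell. The product in the statement is, up to sign, the projection of $v\theta$ to the top cell. So it is enough to prove that $\theta=0$. In this proof internal degrees are measured in units of $q$. We have
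$$[\theta]\doteq v_2^ph_0b_0^2\in \Ext^{5}(BP_*/(p,v_1)),$$
in degree $p^2+3p+1$. Here $h_j$ is the class of $t_1^{p^j}$ and $b_j=\pm\beta P^0h_j$.

First we show that $[\theta]=0$. Let $\mathcal H=\F_p[t_1,t_2]$ be the Hopf algebra in which $t_1$ is primitive and $\Delta t_2=t_2\otimes1+t_1\otimes t_1^p+1\otimes t_2$. Its cohomology ring maps to $\Ext(BP_*/(p,v_1))$. In $H^*(\mathcal H)$ we have $h_0h_1=0$ and $h_1h_2=0$. Applying $\beta P^0$ to the first relation, we get
$$h_2b_0=\pm h_1b_1.$$
Let $\mu\in H^2(\mathcal H)$ be the class of $t_1\otimes t_2^p+t_2\otimes t_1^{p^2}$. Up to sign it lies in the Massey product $\langle h_0,h_1,h_2\rangle$. Since $h_1\langle h_0,h_1,h_2\rangle=\pm\langle h_1,h_0,h_1\rangle h_2$, we have $h_1\mu=\kappa h_2$ for some $\kappa\in H^2(\mathcal H)$ of degree $2p+1$. The May $E_1$-term has no monomials of filtration $3$ and degree $3p+1$, and so $\kappa h_1=0$.

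In $\Ext(BP_*/(p,v_1))$, formula \eqref{eq_etaR} gives $v_2^ph_0=v_2h_2$. The formula
$$\Delta t_3\equiv t_3\otimes1+t_2\otimes t_1^{p^2}+t_1\otimes t_2^p+1\otimes t_3\pm v_2b_1\pmod{p,v_1}$$
of \cite[\S4.3]{Ravenel} gives $v_2b_1=\pm\mu$. Therefore
$$v_2^ph_0b_0^2=v_2h_2b_0^2\doteq v_2b_1h_1b_0\doteq \mu h_1b_0\doteq\kappa h_2b_0\doteq\kappa h_1b_1=0.$$

It remains to show that $\Ext^{5+uq}(BP_*/(p,v_1))$ vanishes in degree $p^2+3p+1+u$ for all $u\ge1$. This group is a subquotient of $\F_p[v_2,v_3,\dots]\otimes H^*(P_*)$, where $P_*$ is the dual of the algebra of reduced powers. In turn, $H^*(P_*)$ is computed by the May spectral sequence, with $E_1=\Lambda(h_{i,j})\otimes\F_p[b_{i,j}]$.

The generators of degree less than $p^2$ are $h_{1,0}$, $h_{1,1}$, $h_{2,0}$, $b_{1,0}$ and $v_2$. Their degrees are $1$, $p$, $p+1$, $p$ and $p+1$. A monomial of filtration $s$ has degree at least $(s-1)p/2$, which excludes $u\ge2$.

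Let $u=1$, so that the filtration is $2p+3$ and the degree is $p^2+3p+2$. The same estimate shows that no generator of degree at least $p^2$ can occur. So the monomial is either $v_2^eh_{1,0}h_{1,1}h_{2,0}b_{1,0}^p$ or $v_2^e h\, b_{1,0}^{p+1}$ with $h\in\{h_{1,0},h_{1,1},h_{2,0}\}$. Among these only $v_2h_{2,0}b_{1,0}^{p+1}$ has the required degree. It does not contribute, because $d_1(h_{2,0}b_{1,0}^{p+1})=\pm h_{1,0}h_{1,1}b_{1,0}^{p+1}\ne0$.
\end{proof}

For $\ell\ge1$ put
$$Y_\ell=(S^0\cup_{\alpha_1}e^q)^{\wedge\ell}.$$
By Lemma \ref{lem_relation}, there is $x_1\in\pi_*Y_1$ whose projection to the top cell is $\beta_1^2\beta_{p+1}$. Let $x_\ell=x_1^{\wedge \ell}\in\pi_*Y_\ell$. It projects to $(\beta_1^2\beta_{p+1})^\ell$ on the top cell, and
$$|x_\ell|=\ell\,(q+2|\beta_1|+|\beta_{p+1}|).$$

\subsection{Stunted classifying spaces}

Let $B=\Sigma^\infty B\Sigma_p$. It has one cell in each of the dimensions $jq-1$ and $jq$, $j\ge1$. Denote by $B[j,l]$ the subquotient with cells in dimensions from $jq-1$ to $lq$.

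The spectrum $B$ is a summand of $\Sigma^\infty B\mathbb Z/p$. The map $B\mathbb Z/p\to\mathbb CP^\infty$ therefore gives a map from $B$ to the summand $Q^1$ of $\Sigma^\infty\mathbb CP^\infty$ with cells in dimensions $jq$. This map is an isomorphism on mod $p$ homology in even degrees. Passing to subquotients and taking fibres, we obtain cofibre sequences
\begin{equation}\label{eq_QBQ}
\Sigma^{-1}Q^1[j,l]\overset{\psi}\longrightarrow Q^0[j,l]\longrightarrow B[j,l]\longrightarrow Q^1[j,l],
\end{equation}
compatible with the inclusions and projections between the subquotients. For $\varepsilon\in\{0,1\}$ the spectrum $Q^\varepsilon[j,l]$ has one cell in each dimension $iq-1+\varepsilon$, $j\le i\le l$. The map $\psi$ is zero on mod $p$ homology and is a rational equivalence. Hence
\begin{equation}\label{eq_resolution}
0\to BP_*\Sigma^{-1}Q^1[j,l]\overset{\psi_*}\longrightarrow BP_*Q^0[j,l]\longrightarrow BP_*B[j,l]\to0
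\end{equation}
is a resolution by $BP_*$-free comodules, and all these spectra are sparse.

Put $J^\varepsilon[j,l]=H_*(Q^\varepsilon[j,l];\F_p)$, and let $D$ act on it as the dual of $P^1$. It has a basis $e_j,\dots,e_l$, and the action of $P^1$ on $H^*(B\mathbb Z/p;\F_p)$ gives
\begin{equation}\label{eq_chain}
De_{i+1}\doteq (i+1-\varepsilon)\,e_i .
\end{equation}

Assume that $l-j\le p$. Then the matrix entries of $\psi_*$ and the coefficients of the coactions have degree at most $pq$, which is less than $|v_2|=|t_2|$. So the entries of $\psi_*$ lie in $(p,v_1)$, and
$$A\otimes_{BP_*}BP_*Q^\varepsilon[j,l]\cong A\otimes J^\varepsilon[j,l]$$
as $\Gamma$-comodules, up to the choice of the sign of $D$. Thus the two-term complex \eqref{eq_resolution} has zero differential after tensoring with $A$, and reduction gives a map
$$(\rho^0,\rho^1):\Ext^s(BP_*B[j,l])\longrightarrow H^s(A\otimes J^0[j,l])\oplus H^{s+1}(A\otimes J^1[j,l]).$$
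It has the following properties.
\begin{itemize}
\item On the image of $\Ext^s(BP_*Q^0[j,l])$ the map $\rho^0$ is given by $\rho$.
\item The map $\rho^1$ is, up to sign, the connecting homomorphism of \eqref{eq_resolution} followed by $\rho$.
\item Each $\rho^\varepsilon$ commutes, up to sign, with the connecting homomorphisms of $B[j,i]\to B[j,l]\to B[i+1,l]$ and of $J^\varepsilon[j,i]\to J^\varepsilon[j,l]\to J^\varepsilon[i+1,l]$.
\end{itemize}
The last property holds because the reductions of the three resolutions form a short exact sequence of complexes with zero differentials.

\begin{proposition}\label{prop_stable}
Let $m_0$ be a positive multiple of $p$, and let
$$m_1=m_0+p,\qquad p/4\le m-m_0\le 3p/4,\qquad 1\le\ell\le p/5,\qquad\varepsilon\in\{0,1\}.$$
Put $d=(m+1)q-2+\varepsilon+|\beta_1|$. There is a map
$$f:\Sigma^{d+1}Y_\ell\longrightarrow B[m+1,m_1]$$
with the following property. Let $\gamma$ be a product of $r-3\ell-1$ elements $\beta_s$ with $p\nmid s$, where $r\le p-2$. Suppose that $k=d+|\gamma|+|x_\ell|$ is at most $p^4/10$. Then the boundary map
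$$\partial:\pi_{k+1}B[m+1,m_1]\longrightarrow\pi_kB[1,m]$$
is non-zero on $f\circ(\gamma x_\ell)$.
\end{proposition}

\begin{proof}
{\it Construction of $f$.} Let $Z$ be a finite spectrum with cells in dimensions $jq$, $|j|\le\ell$. In stems less than $2pq$, the only non-zero stable group in a stem congruent to $-2$ modulo $q$ is generated by $\beta_1$. The only one in a stem congruent to $-3$ is generated by $\alpha_1\beta_1$ (see \cite[\S4.4]{Ravenel}). So in the Atiyah--Hirzebruch spectral sequence only $H_0(Z;\F_p)\otimes\beta_1$ contributes to $\pi_{|\beta_1|}Z$. The only possible differential on it is $z\otimes\beta_1\mapsto \pm Dz\otimes\alpha_1\beta_1$. We obtain a natural surjection
\begin{equation}\label{eq_AH}
\ker\big(D:H_0(Z;\F_p)\to H_{-q}(Z;\F_p)\big)\longrightarrow\pi_{|\beta_1|}Z .
\end{equation}

Put $l=m+1+\ell$, so that $l<m_1$. By \eqref{eq_chain}, the module $J^\varepsilon[m+1,l]$ is a single Jordan block of size $\ell+1$. Since $\ell<p$, up to a shift it is the $\ell$th symmetric power of $H_*(Y_1;\F_p)$. Hence there is a $D$-linear map $H_*(Y_\ell;\F_p)\to J^\varepsilon[m+1,l]$ which is bijective in the top degree. Apply \eqref{eq_AH} to a suitable suspension of the function spectrum from $Y_\ell$ to $Q^\varepsilon[m+1,l]$. We get a map
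$$f_\varepsilon:\Sigma^{d+1}Y_\ell\longrightarrow Q^\varepsilon[m+1,l].$$
The naturality of \eqref{eq_AH} has two consequences. First, the projection of $f_\varepsilon$ to the top cell is, up to a unit, the projection of $Y_\ell$ to its top cell followed by $\beta_1$. Second, $\Sigma\psi\circ f_1=0$, because $\psi$ is zero on mod $p$ homology.

If $\varepsilon=0$, compose $f_0$ with the map to $B[m+1,l]$ in \eqref{eq_QBQ}. If $\varepsilon=1$, choose a lift of $f_1$ to $B[m+1,l]$. In both cases define $f$ by composing further with the inclusion into $B[m+1,m_1]$.

{\it Nontriviality.} The element $\eta_\varepsilon=f_\varepsilon\circ(\gamma x_\ell)$ projects on the top cell to a unit multiple of
$$\beta_1\cdot\gamma\cdot(\beta_1^2\beta_{p+1})^\ell .$$
This is a product of $r$ elements $\beta_s$ with $p\nmid s$. All internal degrees in what follows are at most $k+2p\le p^4/5$. By \eqref{eq_beta}, the class
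$$\rho[\eta_\varepsilon]\in H^{2r}(A\otimes J^\varepsilon[m+1,l])$$
is non-zero. Since $m_1-m\le 3p/4$, Lemma \ref{lem_nonorm} shows that its image $y$ in $H^{2r}(A\otimes J^\varepsilon[m+1,m_1])$ is also non-zero.

Put $\eta=f\circ(\gamma x_\ell)$. Then $\rho^\varepsilon[\eta]=\pm y$. For $\varepsilon=0$ this is naturality, and for $\varepsilon=1$ it follows from \eqref{eq_boundary} applied to \eqref{eq_QBQ}.

Consider the exact sequence
\begin{equation}\label{eq_Jseq}
0\to J^\varepsilon[m_0,m]\to J^\varepsilon[m_0,m_1]\to J^\varepsilon[m+1,m_1]\to0 .
\end{equation}
By \eqref{eq_chain}, its middle term is the sum of a free $\F_p[D]/(D^p)$-module and a one-dimensional module. The latter is spanned by $e_{m_0}$ if $\varepsilon=1$, and by $e_{m_1}$ if $\varepsilon=0$. Let $\delta$ be the connecting homomorphism of \eqref{eq_Jseq} tensored with $A$.

If $\varepsilon=1$, then $e_{m_0}$ maps to zero in the quotient, and so $\delta$ is injective on $H^{2r}$. If $\varepsilon=0$, the quotient is $J^0[m+1,m_1-1]\oplus\F_pe_{m_1}$, and the kernel of $\delta$ is $H^{2r}(A\otimes\F_pe_{m_1})$. The class $y$ lies in the other summand, because $l<m_1$. So in both cases $\delta y\ne0$.

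Let $\eta'$ be the image of $\partial\eta$ in $\pi_kB[m_0,m]$. We have $2r+1<q$, so \eqref{eq_boundary} applies to $B[m_0,m]\to B[m_0,m_1]\to B[m+1,m_1]$. It gives $\rho^\varepsilon[\eta']=\pm\delta y\neq0$. Hence $\partial\eta\ne0$.
\end{proof}

\section{Nontrivial unstable compositions}

\subsection{General lemma about desuspension}\label{sub_desusp}

We use two standard facts about the double suspension at an odd prime (see \cite{Toda} and \cite[\S1.5]{Ravenel}).

\begin{itemize}
\item[(A)] A stable element in the stem $t$ desuspends to $S^a$ if $t\le a(p-1)-2$.
\item[(B)] There are James--Hopf maps $s_m:\Omega^{2m+1}_0S^{2m+1}\to\Omega^\infty B[1,m]$, compatible with the double suspensions and with the inclusions of skeleta. For $m<m_1$, let $F(m,m_1)$ be the fibre of $\Omega_0^{2m+1}S^{2m+1}\to\Omega_0^{2m_1+1}S^{2m_1+1}$. Then the induced map
$$F(m,m_1)\longrightarrow\Omega^\infty\Sigma^{-1}B[m+1,m_1]$$
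is $2mq$-connected.
\end{itemize}
The maps in (B) come from the Snaith splitting \cite{Snaith}; for their compatibility see \cite{Kuhn} and \cite{Thompson}. The connectivity stated in (B) is a weak form of the metastable range, which extends to about $pmq$.

\begin{lemma}\label{lem_desusp}
Let $m$, $m_1$, $\ell$, $d$ and $f$ be as in Proposition \ref{prop_stable}, with $m\ge10p$. Let $\gamma=\beta_1^i\beta_s\beta_{s'}$, where $s\in\{1,2\}$, and put $k=d+|\gamma|+|x_\ell|$. Assume that
$$|\beta_{s'}|\le i\,|\beta_1|\,(p-1),\qquad |x_\ell|\le|\gamma| .$$
Then $\partial(f\circ(\gamma x_\ell))$ lies in the image of
$$(s_m)_*:\pi_{2m+1+k}(S^{2m+1})\longrightarrow\pi_kB[1,m].$$
\end{lemma}
\begin{proof}
Consider the spaces
$$Y'=(S^3\cup_{\alpha_1}e^{2p+1})^{\wedge\ell},\qquad X=S^a\wedge Y',\qquad a=d-3\ell .$$
Then $\Sigma^\infty X=\Sigma^dY_\ell$ and $\dim X=d+\ell q<2mq$. By (B), the map $X\to\Omega^\infty\Sigma^{-1}B[m+1,m_1]$ adjoint to $f$ lifts to $F(m,m_1)$. We obtain a map
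$$g:X\longrightarrow\Omega_0^{2m+1}S^{2m+1}$$
such that $s_m\circ g$ is adjoint to $\partial\circ f$. It remains to represent $\gamma x_\ell$ by a map of spaces $S^k\to X$.

We have $a\ge mq>|\beta_2|+1$, so $\beta_1$ and $\beta_s$ desuspend to $S^a$. Composing their suspensions, we represent $\beta_1^i\beta_s$ by a map $S^{a'}\to S^a$ with $a'\geq i|\beta_1|+2$. By (A), the element $\beta_{s'}$ desuspends to $S^{a'}$. Hence $\gamma$ is represented, up to sign, by a map $\gamma':S^{a+|\gamma|}\to S^a$.

The space $S^{a+|\gamma|}\wedge Y'$ is $(d+|\gamma|-1)$-connected, and $|x_\ell|\le|\gamma|$. By the Freudenthal theorem, $x_\ell$ is represented by a map $x':S^k\to S^{a+|\gamma|}\wedge Y'$. Up to sign, the composition $g\circ(\gamma'\wedge 1)\circ x'$ is the required element.
\end{proof}

\subsection{Nontriviality at a fixed prime}\label{sub_fixed}

For positive integers $m$ and $k$ put $K=\lfloor k/2\rfloor$. Define integers $\nu$, $r$ and $\ell$ by
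\begin{equation}\label{eq_digits}
\begin{aligned}
\nu&\equiv m \pmod p, &&0\le\nu<p,\\
r&\equiv -(K+1)\pmod{p-1}, &&0\le r<p-1,\\
\ell&\equiv\frac{K+1+rp}{p-1}-m-1\pmod{p+1},\quad&&0\le\ell<p+1 .
\end{aligned}
\end{equation}
The fraction is an integer by the choice of $r$.

\begin{theorem}\label{fixedprime}
Let $p$ be a sufficiently large prime, and let
$$10p\le m\le p^3/200,\qquad p^4/20\le k\le p^4/10 .$$
Assume that
\begin{equation}\label{eq_box}
p/4\le\nu\le3p/4,\qquad p/4\le r\le p/3,\qquad 1\le\ell\le p/250 .
\end{equation}
Then $\pi_{2m+1+k}(S^{2m+1})$ has an element of order $p$.
\end{theorem}
\begin{proof}
Put $m_0=m-\nu$, $\varepsilon=k-2K$ and $i=r-3\ell-3$. Then $i\ge p/5$. By \eqref{eq_digits}, there is an integer $\sigma$ such that
$$K+1=(m+1+\ell)(p-1)+\sigma(p^2-1)-rp .$$
Equivalently,
\begin{equation}\label{eq_stem}
k=(m+1+\ell)q-2+\varepsilon+\big(2\sigma(p^2-1)-2pr\big).
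\end{equation}
The expression in the large brackets is the stem of a product of $r$ elements $\beta_s$ whose indices add up to $\sigma$.

Since $mq\le p^4/100$, we have $\sigma\ge(0.02-o(1))p^2$ as $p\to\infty$. So the number
$$\sigma'=\sigma-1-i-\ell(p+3)$$
is at least $0.015p^2$. Write $\sigma'=s+s'$ with $s\in\{1,2\}$ and $p\nmid s'$, and put $\gamma=\beta_1^i\beta_s\beta_{s'}$. The product $\beta_1\gamma(\beta_1^2\beta_{p+1})^\ell$ has $r$ factors, and their indices add up to $\sigma$. Thus \eqref{eq_stem} says that $k=d+|\gamma|+|x_\ell|$, where $d$ is as in Proposition \ref{prop_stable}. By that proposition, $\partial(f\circ(\gamma x_\ell))\ne0$.

The hypotheses of Lemma \ref{lem_desusp} hold. Indeed,
$$|\beta_{s'}|\le k\le 0.1p^4,\qquad i|\beta_1|(p-1)\ge(0.4-o(1))p^4,$$
$$|x_\ell|\le(0.008+o(1))p^4,\qquad|\gamma|\ge(0.03-o(1))p^4 .$$
Hence the $p$-localization of the finite group $\pi_{2m+1+k}(S^{2m+1})$ is non-zero.
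\end{proof}

\subsection{Choice of the prime}

Write $e(x)=\exp(2\pi ix)$. Let $\Lambda$ be the von Mangoldt function, and let $\|x\|$ be the distance from $x$ to the nearest integer. We need two results on primes in an interval $(N,N+H]$, where $H=N^\theta$ and $\theta>2/3$ is fixed.

The first is Huxley's theorem \cite{Huxley} that $\sum_{N<x\le N+H}\Lambda(x)\sim H$. The second is \cite[Theorem 1.3]{MS}. Let $g(x)=\sum_{j=1}^{R}c_j(x-N)^j$ be a real polynomial of fixed degree $R$, and suppose that
$$\Big|\sum_{N<x\le N+H}\Lambda(x)e(g(x))\Big|\ge\frac H{(\log N)^{2}} .$$
Then there is a positive integer $u\le(\log N)^{O(1)}$ such that
\begin{equation}\label{eq_MS}
\|uc_j\|\le(\log N)^{O(1)}H^{-j}\qquad\text{for }1\le j\le R .
\end{equation}

\begin{lemma}\label{lem_primes}
There is a constant $C_0$ with the following property. If
$$C_0k^{1/4}\le m\le k^{3/4}/C_0,$$
then the hypotheses of Theorem \ref{fixedprime} hold for at least $k^{1/4}/(C_0\log k)$ primes $p$.
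\end{lemma}
\begin{proof}
Put $P=(10k)^{1/4}$, and consider the primes $p\in[P,1.1P]$. If $C_0$ is large, then $k$ is large, $m\ge100P$, and these primes satisfy the inequalities on $m$ and $k$ in Theorem \ref{fixedprime}. Consider the functions
$$\varphi_1(x)=-\frac K{x-1},\qquad\varphi_2(x)=\frac K{x^2-1}-\frac m{x+1}+\varphi_1(x),\qquad\varphi_3(x)=\frac mx .$$
By \eqref{eq_digits}, modulo $1$ we have
$$\frac rp\equiv\varphi_1(p)+O(1/p),\qquad\frac\ell p\equiv\varphi_2(p)+O(1/p),\qquad\frac\nu p\equiv\varphi_3(p).$$
So \eqref{eq_box} holds as soon as the fractional parts of $\varphi_1(p)$, $\varphi_2(p)$ and $\varphi_3(p)$ lie in
$$I_1=(0.26,\,0.32),\qquad I_2=(0.001,\,0.003),\qquad I_3=(0.3,\,0.7)$$
respectively.

Divide $[P,1.1P]$, up to a remainder of length $o(P)$, into intervals $(N,N+H]$ with $H=N^\theta$. We choose $\theta$ and $t$ according to the size of $m$.
\begin{itemize}
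\item If $m\le P^{1.2}$, take $\theta=0.7$ and $t=2$. Then $\varphi_3$ varies by $o(1)$ on each interval, and by at least $9$ on $[P,1.1P]$. So on a positive proportion of the intervals the fractional part of $\varphi_3$ stays in $I_3$. We keep only these intervals.
\item If $m>P^{1.2}$, take $\theta=0.9$ and $t=3$, and keep all the intervals.
\end{itemize}
It is enough to show that each remaining interval contains $\gg H/\log P$ primes for which $(\varphi_1(p),\dots,\varphi_t(p))$ lies in $I_1\times\dots\times I_t$ modulo $1$.

Choose a trigonometric polynomial on $(\mathbb R/\mathbb Z)^t$ which has positive mean and is bounded above by the indicator function of this box. Let $L$ bound its frequencies; $L$ is an absolute constant. Prime powers contribute $o(H)$. So, by Huxley's theorem, it suffices to prove that
\begin{equation}\label{eq_expsum}
\sum_{N<x\le N+H}\Lambda(x)e(\varphi(x))=o(H)
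\end{equation}
for $\varphi=a_1\varphi_1+\dots+a_t\varphi_t$, where the $a_i$ are integers, not all zero, with $|a_i|\le L$.

Define
$$W=\begin{cases}P^3,&\text{if }a_1+a_2\ne0,\\ P^2,&\text{if }a_1+a_2=0,\ a_2\ne0,\\ m/P,&\text{if }a_1=a_2=0.\end{cases}$$
The third case occurs only for $t=3$. We have $K\asymp P^4$ and $m\le P^3/C_0$. If $C_0$ is large in terms of $L$, one term of $\varphi$ dominates the others together with its first $41$ derivatives. It is a multiple of $K/(x-1)$, of $K/(x^2-1)$, or of $m/x$ in the three respective cases. Hence
$$|\varphi^{(j)}(x)|\asymp WP^{-j}\qquad\text{for }1\le j\le41,\ \ x\in[P,1.1P].$$
On $(N,N+H]$ the function $\varphi$ therefore differs by $O(P^{-1})$ from its Taylor polynomial of degree $40$ at $N$. The coefficients of this polynomial satisfy $|c_j|\asymp WP^{-j}$.

Write $W=P^w$. Then $0.2\le w\le3$ if $\theta=0.9$, and $2\le w\le3$ if $\theta=0.7$. Take $j=\lceil w+0.05\rceil$. Then
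$$|c_j|\ll P^{-0.05},\qquad|c_j|H^j\asymp P^{w-(1-\theta)j}\gg P^{0.05}.$$
For a positive integer $u\le(\log N)^{O(1)}$ we get $\|uc_j\|=u|c_j|\gg P^{0.05}H^{-j}$. So \eqref{eq_MS} fails, and \eqref{eq_expsum} follows.
\end{proof}

\subsection{Nontriviality of homotopy groups of spheres}

\begin{theorem}\label{main}
There is a constant $C$ such that
$$\pi_{n+k}(S^n)\ne0$$
for all positive integers $n$ and $k$ with $Cn^{4/3}\le k\le n^4/C$. Moreover, this group has an element whose order is a product of at least $k^{1/4}/(C\log k)$ distinct primes, each larger than $k^{1/4}$.
\end{theorem}
\begin{proof}
Write $n=2m+1$ or $n=2m+2$. If $C$ is large, then $m$ and $k$ satisfy the hypothesis of Lemma \ref{lem_primes}. By Theorem \ref{fixedprime}, the group $\pi_{2m+1+k}(S^{2m+1})$ has an element of order $p$ for each of the primes given by that lemma. At an odd prime $S^{2m+1}$ is a retract of $\Omega S^{2m+2}$, so the same holds for $\pi_{2m+2+k}(S^{2m+2})$. The sum of these elements has the required order.
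\end{proof}

\begin{remark}
\rm Both bounds on $k$ come from the size of the prime. The relation $D^{p-1}v_3^{p-1}\doteq v_2^{p(p-1)}$ shows that the detection \eqref{eq_beta} stops working in stems of order $p^4$, so we need $p\gg k^{1/4}$. Chains of length comparable to $p$ require $p\ll n$, which gives $k\ll n^4$. The elements are carried by cells of $B\Sigma_p$ of dimension about $np$, so we need $np\ll k$, which gives $k\gg n^{4/3}$.
\end{remark}

\end{document}
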